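\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\Id}{\textnormal{\textsc{Id}}}
\newcommand{\Sat}{\textnormal{\textsc{Sat}}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\zero}{\mathsf{0}}
\newcommand{\one}{\mathsf{1}}
\newcommand{\Start}{\mathrm{Start}}
\newcommand{\Move}{\mathrm{Move}}
\newcommand{\Goal}{\mathrm{Goal}}
\newcommand{\escl}{\mathord{?}}
\newcommand{\escr}{\mathord{!}}
\newcommand{\sep}{\mathord{\circ}}
\newcommand{\fin}{\mathord{\dashv}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Intermediate problems in semigroup identity checking}
\author{Claude}
\date{Autonomous unpublished manuscript}

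\begin{abstract}
Idziak, Kawa\l{}ek and Krzaczkowski traced the apparently intermediate complexity of circuit problems over certain nilpotent algebras to the size needed to express a conjunction. Their upper bounds depend on an unproved lower bound for that size.

We apply this idea to Sapir's problem of classifying finite semigroups by the complexity of checking identities. We construct finite aperiodic semigroups in which the price of a conjunction can be proved, and can even be programmed. It follows that, unless $\PP=\NP$, identity checking has no $\PP$ versus $\coNP$-complete dichotomy, it realizes infinitely many polynomial-time degrees, and no algorithm recognizes the tractable semigroups. For each $h\geq2$ we also obtain a semigroup whose identities can be checked in time $2^{O(\log^h n)}$, which is optimal under the Exponential Time Hypothesis.
\end{abstract}

\keywords{identity checking, finite semigroups, intermediate problems, undecidability}

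\maketitle

\section{Introduction}

An identity is a pair $u\approx v$ of nonempty words over a set $X$ of variables. It holds in a semigroup $S$ if both words take the same value under every assignment $X\to S$. Each finite semigroup thus defines a problem in $\coNP$:
\begin{itemize}
\item $\Id(S)$ -- given an identity of length $n$, decide whether it holds in $S$.
\end{itemize}
The study of the complexity of these problems goes back to Sapir \cite[Problem 2.4]{KS}. Nilpotent groups are tractable \cite{BL}, while nonsolvable groups \cite{HLMS}, and the semigroups containing them \cite{AVG}, give $\coNP$-complete problems. Hardness also occurs without nonsolvable groups \cite{Kis}, already in the aperiodic six-element Brandt monoid \cite{Seif,Kli}. On the other hand, monoids of triangular Boolean matrices are tractable \cite{Vol}. By analogy with the dichotomy for constraint satisfaction \cite{Bul,Zhuk}, a solution of the classification problem would answer two questions:
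\begin{itemize}
\item Is every $\Id(S)$ either in $\PP$ or $\coNP$-complete?
\item Can one tell from the multiplication table of $S$ whether $\Id(S)$ is in $\PP$?
\end{itemize}
As far as we know, both have remained open.

The closest earlier work is that of Idziak, Kawa\l{}ek and Krzaczkowski \cite{IKK}. In their nilpotent algebras, $h$ nested levels of blocks express a $K$-ary conjunction in size $2^{O(K^{1/h})}$. Under the Exponential Time Hypothesis (ETH) this gives a quasi-polynomial lower bound for circuit satisfiability and equivalence. Conversely, if conjunctions cannot be shorter, then almost constant assignments suffice as witnesses, and quasi-polynomial algorithms follow. The lower bound extends to identities with constants in solvable groups of Fitting length at least three \cite{Weiss,IKKW}. The upper bounds, however, rest on conjectures about modular circuits. So these examples are known to be intermediate only under ETH together with such a conjecture.

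We take from \cite{IKK} the principle that the price of a conjunction determines the complexity from both sides. In our semigroups that price is a theorem. Both questions then have negative answers, under the necessary assumption $\PP\neq\NP$ alone.

\begin{thm}\label{thm-chain}
There is a computable sequence $S_0,S_1,\ldots$ of finite aperiodic semigroups such that $\Id(S_0)$ is $\coNP$-complete and each $\Id(S_{j+1})$ is polynomial-time Turing reducible to $\Id(S_j)$. If $\PP\neq\NP$, then none of these problems is in $\PP$ and none of these reductions can be reversed. In particular, for $j\geq1$ the problem $\Id(S_j)$ is then neither in $\PP$ nor $\coNP$-hard.
\end{thm}

\begin{thm}\label{thm-undec}
From a Turing machine $Z$ one can compute a finite aperiodic semigroup $S$ such that $\Id(S)$ is in $\PP$ if $Z$ halts on the empty input, and is $\coNP$-complete otherwise. Hence, unless $\PP=\NP$, tractability of $\Id(S)$ is an undecidable property of finite semigroups.
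\end{thm}

The running times found in \cite{IKK} also occur, now with unconditional deterministic algorithms.

\begin{thm}\label{thm-hanoi}
For every $h\geq2$ there is a finite aperiodic semigroup $S$ such that $\Id(S)$ can be solved in time $2^{O(\log^h n)}$. Unless ETH fails, there is $\varepsilon>0$ such that it cannot be solved in time $O(2^{\varepsilon\log^h n})$.
\end{thm}

The mechanism is as follows. A word can encode a conjunction of clauses over $K$ variables in a useful way only if it also spells out a solution of a fixed puzzle, played on these $K$ variables. A flaw in the solution is exposed by an almost constant assignment, and such a flaw makes the instance easy. So the length of the shortest solution is the price of the conjunction.

Making malformed instances trivial is a familiar device in non-dichotomy proofs \cite{FV,BG}. The obstacle here is that valid identities remain valid under substitution. No identity can insist that two of its variables be different, or that a variable stand for a single letter. We overcome the first difficulty by using only puzzles whose rules survive the deletion of elements. Section \ref{sect-const} deals with the second one for a bounded number of variables, which then serve as constants. Section \ref{sect-paradigm} turns any puzzle into a semigroup. In Section \ref{sect-program} we show that puzzles can run Turing machines, and we prove Theorems \ref{thm-chain} and \ref{thm-undec}. The diagonalization used there is Ladner's \cite{Lad}, in the padding form due to Impagliazzo (see \cite{DF}). Section \ref{sect-hanoi} derives Theorem \ref{thm-hanoi} from the Tower of Hanoi.

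All logarithms are binary. Once repeated clauses are removed, a 3-CNF formula in $K$ variables has length polynomial in $K$. ETH \cite{IP} says that for some $\varepsilon>0$ the satisfiability of such formulas cannot be decided in time $O(2^{\varepsilon K})$.

\section{Elimination of constants}\label{sect-const}

For a language $L\subseteq\Delta^*$ consider the problem
\begin{itemize}
\item $\Sat(L)$ -- given a word $W$ over $\Delta\cup X$, decide whether $\alpha(W)\in L$ for some substitution $\alpha\colon X\to\Delta^+$.
\end{itemize}
Here $\alpha$ leaves the letters of $\Delta$ unchanged. A \emph{monomial of degree $d$} is a language
\[
A_0^*a_1A_1^*\cdots a_dA_d^*,
\]
where $a_i\in\Delta$ and the sets $A_i\subseteq\Delta$ may be empty. We show that, for a Boolean combination $L$ of monomials, $\Sat(L)$ is equivalent to an identity checking problem.

Let $T_d$ be the monoid of upper triangular Boolean matrices with rows and columns indexed by $0,\ldots,d$. The following facts are known \cite{PS,Vol}. We include the short proofs.

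\begin{lm}\label{lm-tri}
\begin{enumerate}
\item $\Id(T_d)$ is in $\PP$.
\item $T_d$ satisfies $x^{d+1}\approx x^{d+2}$.
\item If $L$ is a Boolean combination of monomials of degree at most $d$, then every identity of $T_d$ holds in the syntactic semigroup of $L$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $u=x_1\cdots x_n$ and let $\beta$ be an assignment in $T_d$. The $(p,q)$ entry of $\beta(u)$ is $1$ iff there is a path $p=q_0\leq\cdots\leq q_n=q$ such that each $\beta(x_i)$ has $1$ at $(q_{i-1},q_i)$. There are $O(n^d)$ paths, and for each of them there is a least assignment with this property. Multiplication is monotone. So $\beta(u)\leq\beta(v)$ holds for all $\beta$ iff, for every path, its least assignment gives $v$ the entry $1$ at $(q_0,q_n)$. Testing both inequalities proves (1).

A path with more than $d$ steps has a stationary step, which can be repeated or deleted. This gives (2).

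For (3), take the automaton of a monomial, with loops labelled by $A_i$ at state $i$ and an edge labelled by $a_i$ from $i-1$ to $i$. Its transition matrices define a homomorphism into $T_d$ that recognizes the monomial. Hence $L$ is recognized by a homomorphism into a power of $T_d$.
\end{proof}

\begin{prp}\label{prp-const}
Let $L\subseteq\Delta^*$ be a Boolean combination of monomials. One can construct a finite aperiodic semigroup $S$ with the following properties.
\begin{enumerate}
\item[(a)] From a word $W$ one can compute in polynomial time an identity that fails in $S$ iff $W$ is a positive instance of $\Sat(L)$.
\item[(b)] $\Id(S)$ can be solved in polynomial time with an oracle for $\Sat(L)$, using queries of length $O(n)$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\Delta=\{\delta_1,\ldots,\delta_m\}$. Add two new letters to form $\Omega=\Delta\cup\{\flat,\fin\}$, and put
\[
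D=\delta_1\cdots\delta_m\fin,\qquad L'=D\,\flat^+\,\fin\,L\,\fin .
\]
The passage from $L$ to $L'$ sends monomials to monomials and preserves unions, intersections and differences. So $L'$ is a Boolean combination of monomials, say of degree at most $d$. Let $\eta$ be its syntactic homomorphism. Call a word \emph{live} if it is a prefix of a word in $L'$, and \emph{dead} otherwise. This depends only on its image under $\eta$, and extensions of dead words to the right are dead.

Put $N=m+d+3$. For $w,w'\in\Omega^+$ write $w\sim w'$ if $w=w'$, or if all of the following hold:
\begin{itemize}
\item both words have length at least $N$, and their first $N-1$ letters agree,
\item $\eta(w)=\eta(w')$,
\item their $N$-th letters agree, or both words are dead.
\end{itemize}
This is an equivalence relation of finite index, and it is preserved by appending a letter. It is also preserved by prepending a letter, since then the first $N$ letters agree. Put
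\[
S=(\Omega^+/{\sim})\times T_d.
\]
By Lemma \ref{lm-tri} we have $w^i\sim w^{i+1}$ for large $i$, and $S$ is aperiodic.

We first determine when an identity $u\approx v$ with $u\neq v$ holds in $S$. It has to hold in $T_d$. Moreover, both words must have length at least $N$ and share their first $N-1$ variables, as otherwise a substitution of single letters separates them modulo $\sim$. These conditions can be checked in polynomial time, so assume them. By Lemma \ref{lm-tri}(3), $\eta(\alpha(u))=\eta(\alpha(v))$ for every $\alpha\colon X\to\Omega^+$. Let $x$ and $y$ be the $N$-th variables of $u$ and $v$. If one of the first $N-1$ variables receives two or more letters, then $\alpha(u)$ and $\alpha(v)$ agree on the first $N$ letters. Therefore the identity fails iff there is $\alpha$ such that
\begin{itemize}
\item[$(*)$] the first $N-1$ variables of $u$ receive single letters, the words $\alpha(x)$ and $\alpha(y)$ start with different letters, and $\alpha(u)$ is live.
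\end{itemize}

For (a), take new variables $c_1,\ldots,c_m,e,z$, and let $\widehat W$ be $W$ with every $\delta_i$ replaced by $c_i$. Put
\[
u=c_1\cdots c_m\,e\,z^{d+1}\,e\,\widehat W\,e,\qquad
v=c_1\cdots c_m\,e\,z^{d+2}\,e\,\widehat W\,e .
\]
This identity holds in $T_d$. Its sides share the first $N-1$ variables, and their $N$-th variables are $e$ and $z$. Condition $(*)$ forces $\alpha(c_i)=\delta_i$, $\alpha(e)=\fin$ and $\alpha(z)=\flat$. Under these values $\alpha(u)$ is live iff $\alpha(\widehat W)\in L$. This proves (a).

For (b), fix a finite set $R$ of representatives of the $\sim$-classes. Replacing the value of a variable by its representative preserves $(*)$. So we can try all values in $R$ for the first $N-1$ variables and for $x,y$, keeping those that meet the first two requirements of $(*)$. For each choice $u$ becomes a word $U$ over $\Omega\cup X$ that starts with $N-1$ letters, and we must decide whether some $\alpha(U)$ is live. This happens iff $U$, or $U$ followed by a new variable, can be mapped into $L'$.

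A word that starts with $N-1$ letters can be mapped into $L'$ only if it starts with $D\flat$. After this prefix its image has exactly two letters $\fin$, so at most two variables have $\fin$ in their values. Try all choices of at most two variables and of their values in $R$. For a correct choice the resulting word has the form
\[
D\,\flat\,U_1\,\fin\,U_2\,\fin,\qquad U_1\in(\{\flat\}\cup X)^*,\quad U_2\in(\Delta\cup X)^*.
\]
The variables of $U_1$ must take values in $\flat^+$, and those of $U_2$ in $\Delta^+$. So such a word can be mapped into $L'$ iff $U_1$ and $U_2$ have no common variable and $U_2$ is a positive instance of $\Sat(L)$. Altogether we make polynomially many queries of length $O(n)$.
\end{proof}

\section{A paradigm for priced conjunctions}\label{sect-paradigm}

\begin{df}
A \emph{puzzle} $\Pi$ consists of an arity $a\geq1$, a finite nonempty set $\Sigma$ of colors, and three universal first-order sentences $\Start(C)$, $\Move(C,C')$ and $\Goal(C)$.

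A \emph{position} on a finite linearly ordered set $U$ is a map $C$ from the non-increasing $a$-tuples over $U$ to $\Sigma$. The atomic formulas are $y<y'$, $y=y'$ and $C(y_1,\ldots,y_a)=\sigma$, and likewise for $C'$. An atomic formula of the last kind is false unless $y_1\geq\cdots\geq y_a$.

A \emph{solution} on $U$ is a sequence $C_1,\ldots,C_\ell$ of positions, with $\ell\geq1$, that satisfies $\Start(C_1)$, $\Goal(C_\ell)$, and $\Move(C_i,C_{i+1})$ for all $i<\ell$. The \emph{price} $c_\Pi(K)$ is the least length of a solution on a set of size $K\geq1$, or $\infty$ if there is none.
\end{df}

Since the sentences are universal, a solution restricts to a solution on every nonempty subset. Hence $c_\Pi$ is non-decreasing. The aim of this section is the following theorem.

\begin{thm}\label{thm-transfer}
From a puzzle $\Pi$ one can compute a finite aperiodic semigroup $S_\Pi$ with the following properties.
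\begin{enumerate}
\item[(a)] Given a solution of $\Pi$ on a $K$-element set and a 3-CNF formula $\Phi$ in $K$ variables, one can compute in polynomial time an identity that holds in $S_\Pi$ iff $\Phi$ is unsatisfiable.
\item[(b)] $\Id(S_\Pi)$ can be solved in polynomial time with an oracle for 3-SAT, in such a way that the number $K$ of variables in each query satisfies $c_\Pi(K)=O(n)$.
\end{enumerate}
\end{thm}

The semigroup $S_\Pi$ is obtained by applying Proposition \ref{prp-const} to a language $L_\Pi$, which we now describe.

\subsection{The structure of $L_\Pi$}

We may assume that each of the three sentences is $\forall y_1\ldots\forall y_r$ followed by a quantifier-free \emph{matrix}, with $r\geq1$. Fix a color $\sigma_0$. The alphabet $\Delta$ is the disjoint union of
\begin{itemize}
\item the \emph{points}: two letters $\zero,\one$, and the nonempty subsets of $\{1,\ldots,r\}$, which we call \emph{marked} points,
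\item the \emph{left letters} $\sep$ and $\escl$,
\item the letter $\$$,
\item the \emph{right letters}: the colors, the letters $\#$ and $\escr$, and a letter $[\epsilon]$ for every $\epsilon\in\{\zero,\one\}^3$.
\end{itemize}
A word is \emph{well typed} if no two points are adjacent in it and it has the form $\lambda\,\$\,\beta$, where $\lambda$ consists of points and left letters, and $\beta$ consists of points and right letters. The letters $\#$ cut $\beta$ into \emph{blocks} $\beta_1,\ldots,\beta_\ell$, where $\ell\geq1$.

The blocks are meant to describe positions, and the marked points select the elements on which a rule is tested. For $s\leq r$, let $p_s$ be the place in $\lambda$ of the first marked point that contains $s$. For $s_1,\ldots,s_a\leq r$, the \emph{probe} $(s_1,\ldots,s_a)$ scans a block from left to right. It finds the first marked point containing $s_1$, then the first later one containing $s_2$, and so on up to $s_a$. Finally it finds the first later color and returns it. If one of these searches fails, it returns $\sigma_0$. (Probes are one-way turtle programs in the sense of \cite{STV}.)

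When all of $p_1,\ldots,p_r$ exist, we evaluate atomic formulas as follows. The variables $y_s$ are compared as the places $p_s$ are. The formula $C(y_{s_1},\ldots,y_{s_a})=\sigma$ is true for a block iff $p_{s_1}\geq\cdots\geq p_{s_a}$ and the probe $(s_1,\ldots,s_a)$ returns $\sigma$ on that block. A well typed word is called
\begin{itemize}
\item \emph{faulty} if it contains $\escl$ or $\escr$, or if all the $p_s$ exist and one of the following is false: the matrix of $\Start$ for $\beta_1$, the matrix of $\Move$ for some pair $\beta_i,\beta_{i+1}$, or the matrix of $\Goal$ for $\beta_\ell$,
\item \emph{satisfied} if it contains no marked point and no factor $[\epsilon]\,\epsilon_1\sigma_0\epsilon_2\sigma_0\epsilon_3$, where $\epsilon=(\epsilon_1,\epsilon_2,\epsilon_3)$.
\end{itemize}
The language $L_\Pi$ consists of the well typed words that are faulty or satisfied.

\begin{lm}\label{lm-mon}
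There is a finite union $E$ of monomials, each having $\zero$ in all of its sets $A_i$, such that a well typed word is faulty iff it lies in $E$. Consequently, $L_\Pi$ is a Boolean combination of monomials.
\end{lm}

\begin{proof}
For each faulty word $w$ we find a monomial of bounded degree that contains $w$, has $\zero$ in all the $A_i$, and contains no well typed word that is not faulty. This suffices, as there are finitely many monomials of bounded degree.

If $w$ contains $\escl$ or $\escr$, take $\Delta^*\escl\Delta^*$ or $\Delta^*\escr\Delta^*$. Otherwise fix the block, or the pair of blocks, for which a matrix is false. Record in $w$ the letter $\$$, the places $p_s$, the letters $\#$ bordering the fixed blocks, and all places at which some probe ends a search in these blocks. At most $r+4+2r^a(a+1)$ places are recorded. Their letters, in order, are the $a_i$ of the monomial. They cut $w$ into gaps, and the set $A_i$ of a gap is obtained by removing from $\Delta$
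\begin{itemize}
\item the marked points containing $s$, for each $s$ such that the gap precedes $p_s$,
\item the letter $\#$, if the gap lies in one of the fixed blocks,
\item every letter that some probe is looking for while it crosses the gap.
\end{itemize}
The monomial contains $w$, and $\zero$ is never removed. Take any well typed word in it. Its places $p_s$ are the recorded ones, and the factors corresponding to the fixed blocks are again blocks. They are first, consecutive or last, as required, and every probe returns the same color on them as in $w$. So the same matrix is false.

The remaining conditions in the definition of $L_\Pi$ restrict the letters on the two sides of $\$$ or forbid finitely many factors. They are Boolean combinations of monomials.
\end{proof}

An automaton for $L_\Pi$ and a bound on the degrees of its monomials can be computed from $\Pi$. This is all that the construction in Proposition \ref{prp-const} needs. So Theorem \ref{thm-transfer} follows from that proposition and Lemmas \ref{lm-lower} and \ref{lm-upper} below.

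\subsection{Lower bound}

\begin{lm}\label{lm-lower}
From a solution $C_1,\ldots,C_\ell$ on $\{1,\ldots,K\}$ and a 3-CNF formula $\Phi$ in $x_1,\ldots,x_K$, one can compute in polynomial time a word $W$ that is a positive instance of $\Sat(L_\Pi)$ iff $\Phi$ is satisfiable.
\end{lm}

\begin{proof}
For a position $C$ and a non-increasing tuple $(i_1,\ldots,i_j)$, where $1\leq j\leq a$, define words by
\begin{align*}
B(i_1,\ldots,i_a)&=x_{i_a}\,C(i_1,\ldots,i_a),\\
B(i_1,\ldots,i_j)&=x_{i_j}\,\sigma_0\prod_{i=1}^{i_j}B(i_1,\ldots,i_j,i)\qquad\text{for } j<a.
\end{align*}
Put $B_C=B(1)B(2)\cdots B(K)$. Note that $B(i_1,\ldots,i_j)$ contains only variables of index at most $i_j$.

We may assume that every clause of $\Phi$ has exactly three literals, possibly repeated. If their variables are $x,x',x''$, and $\epsilon$ lists the values that make the respective literals false, we code the clause by $[\epsilon]\,x\,\sigma_0\,x'\,\sigma_0\,x''$. Let $F$ be the concatenation of these codes, and put
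\[
W=x_1\sep x_2\sep\cdots x_K\sep\ \$\ B_{C_1}\#B_{C_2}\#\cdots\#B_{C_\ell}\,F .
\]
Every variable occurs on both sides of $\$$. So if $\alpha(W)$ is well typed, then each $\alpha(x_i)$ consists of points only, and therefore is a single point. Conversely, every substitution of single points gives a well typed word.

No such substitution gives a faulty word. Indeed, suppose that all the $p_s$ exist, and let $u_s$ be the least $i$ such that $\alpha(x_i)$ is a marked point containing $s$. The $u_s$ are ordered as the $p_s$ are. Let $u_{s_1}\geq\cdots\geq u_{s_a}$, and run the probe $(s_1,\ldots,s_a)$ on the block of $C_i$. By the remark on indices, it stops successively at the first letters of
\[
B(u_{s_1}),\quad B(u_{s_1},u_{s_2}),\quad\ldots,\quad B(u_{s_1},\ldots,u_{s_a}).
\]
It then returns $C_i(u_{s_1},\ldots,u_{s_a})$. Thus each matrix gets its true value at $(u_1,\ldots,u_r)$, and all of them hold because we started with a solution.

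Hence $\alpha(W)\in L_\Pi$ iff $\alpha(W)$ is well typed and satisfied. This says exactly that $\alpha$ takes values in $\{\zero,\one\}$ and falsifies no clause of $\Phi$.
\end{proof}

\subsection{Upper bound}

\begin{lm}\label{lm-upper}
There is a polynomial-time algorithm that, given an instance $W$ of $\Sat(L_\Pi)$, either decides it or returns an equivalent instance of 3-SAT in $K\geq1$ variables with $c_\Pi(K)\leq|W|$.
\end{lm}

\begin{proof}
We first dispose of substitutions of longer words. If $W$ contains two letters $\$$, the answer is negative. Suppose it contains exactly one, so that $W=W_1\$W_2$. Let $\alpha_0$ send the variables that occur only in $W_1$ to $\escl$, those that occur only in $W_2$ to $\escr$, and all others to $\zero$. If some $\alpha(W)$ is well typed, then $\alpha$ gives a single point to each variable that occurs on both sides. It follows that $\alpha_0(W)$ is well typed too. So we reject if $\alpha_0(W)$ is not well typed, and we accept if it is well typed and contains $\escl$ or $\escr$.

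If $W$ contains no $\$$, then this letter must come from a variable that occurs once. Changing the value of that variable to $\$\escr$ keeps the image well typed and makes it faulty. So we try this value for each variable in turn. The previous paragraph decides every resulting instance.

We are left with a word $W=W_1\$W_2$ in which every variable occurs on both sides, and for which the well typed images are exactly the images under substitutions of single points.

Next we decide whether one of these images is faulty. Let $d$ bound the degrees of the monomials in Lemma \ref{lm-mon}. If $\alpha(W)$ lies in such a monomial, then at most $d$ variables supply its letters $a_i$. Resetting all other variables to $\zero$ keeps the word in the monomial. So it suffices to examine the polynomially many substitutions that differ from the constant $\zero$ in at most $d$ variables. If one of them gives a faulty word, we accept.

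Suppose that none does. Then no image is faulty. If $W$ itself contains a marked point, no image is satisfied either, and we reject. If $W$ has no variables, we evaluate it. Otherwise let $U$ be the set of its variables, ordered by their first occurrences in $W_1$, and let $K=|U|$.

The letters $\#$ cut $W_2$ into $\ell\leq|W|$ pieces. We let the $i$-th piece define a position $C_i$ on $U$. To find $C_i(v_1,\ldots,v_a)$, search the piece for the first $v_1$, then for the first later $v_2$, and so on, and take the first color after the occurrence of $v_a$ found. If a search fails, take $\sigma_0$.

Given $(u_1,\ldots,u_r)\in U^r$, substitute for each variable $x$ the marked point $\{s:u_s=x\}$, or $\zero$ if this set is empty. As $W$ contains no marked point, $p_s$ is the first occurrence of $u_s$. For the same reason, the probe $(s_1,\ldots,s_a)$ returns $C_i(u_{s_1},\ldots,u_{s_a})$ on the $i$-th block whenever this tuple is non-increasing. The image is not faulty, so all the matrices hold at $(u_1,\ldots,u_r)$. This tuple was arbitrary. Therefore $C_1,\ldots,C_\ell$ is a solution, and $c_\Pi(K)\leq|W|$.

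Finally, $W$ is a positive instance iff some assignment $U\to\{\zero,\one\}$ avoids the factors $[\epsilon]\,\epsilon_1\sigma_0\epsilon_2\sigma_0\epsilon_3$. Each occurrence of a letter $[\epsilon]$ in $W$ imposes at most one clause, with at most three literals. We return the conjunction of these clauses.
\end{proof}

\section{Programming the price}\label{sect-program}

Two conventions make puzzles easier to describe. First, a position may consist of finitely many relations on $U$, or functions from powers of $U$ to finite sets. Choose $a$ to be at least all their arities. The color of a non-increasing $a$-tuple records their values on all tuples formed from its entries. Conversely, the value at a tuple is read from a coloring by sorting the tuple, with ties broken by index, and repeating its last entry. This reading is quantifier-free and makes sense for every coloring. Second, we use conjunctions and disjunctions of universal sentences, since they are equivalent to universal sentences.

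\subsection{Puzzles that run machines}

Let $\mathcal M$ be a deterministic one-tape Turing machine that recognizes the ends of its tape and never leaves it. Start it on the first cell of a blank tape with $s^2$ cells. Let $\tau(s)$ be the number of configurations up to and including the first accepting one, or $\infty$ if it never accepts. Put $\tau^*(k)=\max_{1\leq s\leq k}\tau(s)$.

A universal sentence cannot require that two consecutive elements be declared neighbors. So the tape cannot simply be laid out on $U$. Instead we run the machine on all subsets of $U$, in the order of a binary counter, and this forces one run to be exact.

\begin{lm}\label{lm-machine}
From $\mathcal M$ one can compute a puzzle $\Pi$ with
\[
\tau(K)\leq c_\Pi(K)\leq2^K\tau^*(K).
\]
If the upper bound is finite, a solution can be computed in time polynomial in it.
\end{lm}

\begin{proof}
A position contains a set $Y\subseteq U$ of \emph{selected} elements and a relation $G(u,v)$, defined for $u<v$. The intended meaning of $G(u,v)$ is that no selected element lies strictly between $u$ and $v$. We also allow either $u=-\infty$ or $v=+\infty$, which amounts to two more unary relations.

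The \emph{cells} are the pairs of selected elements. A cell $(u,v)$ is \emph{first} if $G(-\infty,u)$ and $G(-\infty,v)$ hold. It is \emph{last} if $G(u,+\infty)$ and $G(v,+\infty)$ hold. A cell $(u',v')$ \emph{follows} $(u,v)$ if
\begin{itemize}
\item $u=u'$, $v<v'$ and $G(v,v')$, or
\item $u<u'$, $G(u,u')$, $G(v,+\infty)$ and $G(-\infty,v')$.
\end{itemize}
When $G$ has its intended meaning, this describes the lexicographic order on $Y^2$.

The position assigns to each cell a content, which is a tape symbol, possibly together with a state of $\mathcal M$. The contents are \emph{initial} if every first cell carries a blank with the initial state, and every other cell carries just a blank. They are \emph{accepting} if no cell carries a non-accepting state. Both conditions are universal.

The sentence $\Start$ says that $Y$ is empty and $G$ is true everywhere. The sentence $\Goal$ says that $Y=U$ and the contents are accepting. The sentence $\Move$ allows two kinds of moves.

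A \emph{step} keeps $Y$ and $G$, and imposes the following condition on all cells $p^-,p,p^+$. Suppose that $p$ is first or follows $p^-$, and that $p$ is last or is followed by $p^+$. Then the new content of $p$ is given by the local rule of $\mathcal M$, applied to the old contents of $p^-,p,p^+$. An end marker replaces $p^-$ if $p$ is first, and replaces $p^+$ if $p$ is last.

An \emph{increment} requires the old contents to be accepting and the new ones to be initial. It uses a partition of $U$ into consecutive intervals $I<J<R$, stored in the new position, with $|J|\leq1$. Any of the intervals may be empty. We count $-\infty$ as a member of $I$ and $+\infty$ as a member of $R$. The selection does not change on $I$. The element of $J$, if there is one, changes from unselected to selected. All elements of $R\cap U$ change from selected to unselected. For $u<v$, the new value of $G(u,v)$ is
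\[
\begin{cases}
\text{its old value}&\text{if } v\in I\cup J,\\
\text{false}&\text{if } u\in I \text{ and } v\in R,\\
\text{true}&\text{if } u\in J\cup R.
\end{cases}
\]
Each kind of move is described by a universal sentence.

For the upper bound, always let $J$ consist of the largest unselected element. Then $Y$ runs through all subsets of $U$, and $G$ keeps its intended meaning. After each increment we run $\mathcal M$ on $|Y|^2$ cells until it accepts. This gives a solution of length at most $2^K\tau^*(K)$.

For the lower bound, take any solution on $U=\{1,\ldots,K\}$, and write $0$ and $K+1$ for $-\infty$ and $+\infty$. We claim that the following hold up to and including the first position with $Y=U$.
\begin{enumerate}
\item If $G(u,v)$ holds, then no selected element lies strictly between $u$ and $v$.
\item If $0\leq u\leq K$ and all of $1,\ldots,u$ are selected, then $G(u,u+1)$ holds.
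\end{enumerate}
Both are true at the start and are preserved by steps. Increments preserve (1), as the three cases above show directly.

To check (2), consider an increment from a position with $Y\neq U$, after which $1,\ldots,u$ are selected. If $u\in J\cup R$, then $G(u,u+1)$ becomes true. If $u\in I$, then $1,\ldots,u$ were selected before the move, so $G(u,u+1)$ was true. It stays true unless $u+1\in R$. But in that case $J$ is empty and all of $u+1,\ldots,K$ were selected before the move, contrary to $Y\neq U$. This proves the claim.

Thus, at the first position with $Y=U$, the relation $G$ is exactly the successor relation. This position is produced by an increment, so it carries the initial configuration on $K^2$ cells. The steps that follow simulate $\mathcal M$ faithfully. The solution can neither end nor make an increment until $\mathcal M$ accepts. So it has at least $\tau(K)$ positions.
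\end{proof}

The factor $2^K$ is too large for our purposes. We make it linear by playing on a logarithmic number of elements. The counting argument below is the classical bound of Erd\H{o}s and Hajnal for the chromatic number of shift graphs.

\begin{lm}\label{lm-log}
From a puzzle $\Pi$ one can compute a puzzle $\Pi'$ such that $c_{\Pi'}(K)=c_\Pi(\lceil\log K\rceil)$ for all $K\geq2$. A solution of $\Pi$ on $\lceil\log K\rceil$ elements can be converted into one of $\Pi'$ on $K$ elements in time polynomial in $K$ and its length.
\end{lm}

\begin{proof}
Let $V$ be the set of pairs $(u,v)$ from $U$ with $u<v$. A position of $\Pi'$ consists of a binary relation $\preceq$ on $V$ and a coloring of $V^a$. Moves do not change $\preceq$. At the start we require $\preceq$ to be a total preorder in which $(u,v)$ and $(v,w)$ are never equivalent. In addition we impose the three sentences of $\Pi$, with their variables ranging over $V$. The symbols $<$ and $=$ are read as the strict part and the equivalence of $\preceq$. All these requirements are universal.

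Take a solution of $\Pi'$ on $K$ elements in which $\preceq$ has $q$ classes. Restricting it to one representative of each class gives a solution of $\Pi$ on $q$ elements. For $v\in U$, let $Q(v)$ be the set of classes of the pairs $(u,v)$ with $u<v$. If $v<w$, then the class of $(v,w)$ lies in $Q(w)$ but not in $Q(v)$. So these $K$ sets are distinct, and $2^q\geq K$. As $c_\Pi$ is non-decreasing, we get $c_{\Pi'}(K)\geq c_\Pi(\lceil\log K\rceil)$.

Conversely, let $U=\{0,\ldots,K-1\}$, and classify each pair by the most significant bit in which its entries differ. There are $\lceil\log K\rceil$ classes. If $u<v<w$, then $v$ has the digit $1$ at the bit of $(u,v)$ and the digit $0$ at the bit of $(v,w)$. So these two pairs are not equivalent. A solution of $\Pi$ on the set of classes now pulls back to a solution of $\Pi'$.
\end{proof}

\begin{cor}\label{cor-price}
From $\mathcal M$ one can compute a puzzle $\Pi$ such that, for $K\geq2$ and $k=\lceil\log K\rceil$,
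\[
\tau(k)\leq c_\Pi(K)\leq2K\tau^*(k).
\]
If the upper bound is finite, a solution can be computed in time polynomial in it. \qed
\end{cor}

\subsection{Undecidability}

\begin{proof}[Proof of Theorem \ref{thm-undec}]
On a tape of $s^2$ cells, let $\mathcal M$ simulate the first $s^2-1$ steps of $Z$ on the empty input, using a separate track as a counter. It loops forever if $Z$ halts within these steps, and accepts otherwise. Let $\Pi$ be the puzzle of Corollary \ref{cor-price}, and put $S=S_\Pi$.

If $Z$ never halts, then $\tau(s)$ is bounded by a polynomial. So solutions on $K$ elements can be computed in time polynomial in $K$, and $\Id(S)$ is $\coNP$-complete by Theorem \ref{thm-transfer}(a).

If $Z$ halts, then $c_\Pi(K)=\infty$ for all large $K$. The queries in Theorem \ref{thm-transfer}(b) then have a bounded number of variables, so $\Id(S)$ is in $\PP$.
\end{proof}

\subsection{An infinite chain}

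Fix an effective enumeration $M_1,M_2,\ldots$ of deterministic Turing machines in which every machine occurs infinitely often. Consider the following process, carried out in stages by a fixed machine. Stage $i$ writes down all strings in order of length. For a string of length $n$, it decides by brute force whether the string is a satisfiable 3-CNF formula, and it runs $M_i$ on the string for $(n+2)^{2^i}$ steps. The stage ends as soon as $M_i$ fails to give the correct answer in that time.

Let $H(s)$ be the number of the stage in progress after $\lfloor\log s\rfloor$ steps of the process. Then $H$ is non-decreasing and $1\leq H(s)\leq1+\log s$. If $\PP\neq\NP$, every stage ends, so $H$ is unbounded. For $j\geq0$ put
\[
m_j(s)=\min\bigl(s\,H(s)^j,\ s^2\bigr).
\]
This function is non-decreasing, is at least $s$, and equals $sH(s)^j$ for all large $s$.

\begin{lm}\label{lm-diag}
If $\PP\neq\NP$, then for no $j$ can 3-SAT be solved in time
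\[
n^{O(1)}\,2^{O(m_j(\lceil\log K\rceil))}
\]
on formulas of length $n$ with $K\geq2$ variables.
\end{lm}

\begin{proof}
Since $K\leq n$, such an algorithm would give a Turing machine that decides 3-SAT on all strings of length $n$ within $(n+2)^{\gamma H(n+1)^j}$ steps, for a constant $\gamma$. Choose $i$ so that $M_i$ is this machine and $\gamma i^j\leq2^i$. Stage $i$ ends on some string, say of length $n$. That string was written down, so the stage ends after more than $n$ steps of the process. Hence $H(n+1)\leq i$. But then $M_i$ answers correctly on this string within $(n+2)^{2^i}$ steps, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-chain}]
On a tape of $s^2$ cells, let $\mathcal M_j$ compute $m_j(s)$, mark that many cells, count through all their binary contents, and accept. The computation of $m_j(s)$ takes time polynomial in $s$ and space $O(s^2)$, so it fits on the tape once the alphabet is enlarged. Let $\Pi_j$ be the puzzle that Corollary \ref{cor-price} gives for $\mathcal M_j$, and put $S_j=S_{\Pi_j}$. With $k=\lceil\log K\rceil$ we have
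\begin{equation}\label{eq-price}
2^{m_j(k)}\leq c_{\Pi_j}(K)\leq2^{O(m_j(k))},
\end{equation}
and a solution can be computed in time $2^{O(m_j(k))}$. Formulas with only one variable are always solved directly.

As $m_0(k)=k$, Theorem \ref{thm-transfer}(a) shows that $\Id(S_0)$ is $\coNP$-complete. To reduce $\Id(S_{j+1})$ to $\Id(S_j)$, run the algorithm of Theorem \ref{thm-transfer}(b). By \eqref{eq-price}, each of its queries satisfies $m_j(k)\leq m_{j+1}(k)=O(\log n)$. So Theorem \ref{thm-transfer}(a) turns the query into an identity for $S_j$ in time polynomial in $n$.

Now assume that $\PP\neq\NP$. If $\Id(S_j)$ were in $\PP$, then Theorem \ref{thm-transfer}(a) would give an algorithm excluded by Lemma \ref{lm-diag}.

Finally, suppose that $\Id(S_j)$ is polynomial-time Turing reducible to $\Id(S_{j+1})$. Take a 3-CNF formula in $K$ variables without repeated clauses, and put $m=m_j(k)$. Apply Theorem \ref{thm-transfer}(a) for $\Pi_j$, then the supposed reduction, and then Theorem \ref{thm-transfer}(b) for $\Pi_{j+1}$. For some constant $\gamma$, this decides the formula within $2^{\gamma m}$ steps, using queries to 3-SAT. Moreover, by \eqref{eq-price} we can choose $\gamma$ so that every query with $K'\geq2$ variables satisfies $m_{j+1}(k')\leq\gamma m$, where $k'=\lceil\log K'\rceil$.

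Since $H$ is unbounded, there is $k_0$ such that $m_{j+1}(k')\geq2\gamma\,m_j(k')$ for all $k'\geq k_0$. We answer the queries with $k'<k_0$ by brute force. All other queries satisfy $m_j(k')\leq m/2$, and we answer them recursively. The recursion has depth at most $1+\log m$, and the number of calls at each depth is at most
\[
2^{\gamma m}\cdot2^{\gamma m/2}\cdot2^{\gamma m/4}\cdots\leq2^{2\gamma m}.
\]
The total time is $2^{O(m)}$, which contradicts Lemma \ref{lm-diag}.

In particular, for $j\geq1$ the $\coNP$ problem $\Id(S_{j-1})$ does not reduce to $\Id(S_j)$, so $\Id(S_j)$ is not $\coNP$-hard.
\end{proof}

\section{The Hanoi case}\label{sect-hanoi}

The price $2^{\Theta(K^{1/h})}$, conjectured in \cite{IKK} for conjunctions built from modular gates, is the known price of a classical puzzle. Szegedy \cite{Sz} proved that, for fixed $h$, moving a tower of $K$ discs with $h+2$ pegs takes $2^{\Omega(K^{1/h})}$ moves. Chen and Shen \cite{CS} determined the optimal number to be $2^{(1+o(1))(h!\,K)^{1/h}}$.

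\begin{proof}[Proof of Theorem \ref{thm-hanoi}]
Let $\Pi$ have arity $1$, with the $h+2$ pegs as colors. The elements of $U$ are discs, ordered by size. The sentences $\Start$ and $\Goal$ put all discs on the first and on the second peg, respectively. The sentence $\Move$ says that, for all $u\neq v$,
\[
C(u)\neq C'(u)\ \Longrightarrow\ C(v)=C'(v)\ \wedge\ \bigl(v<u\Rightarrow C(v)\notin\{C(u),C'(u)\}\bigr).
\]
So a move either changes nothing or is a legal move of the Tower of Hanoi. Therefore $c_\Pi(K)=2^{\Omega(K^{1/h})}$. The queries in Theorem \ref{thm-transfer}(b) thus have $O(\log^h n)$ variables. Answering them by brute force solves $\Id(S_\Pi)$ in time $2^{O(\log^h n)}$.

For the lower bound we need explicit solutions. They come from the same nesting of blocks as the conjunctions in \cite{IKK}. We claim that $s^h$ discs can be moved with $h+2$ pegs in at most $2^{hs}$ moves. For $h=1$ this is the usual three-peg solution. For larger $h$, group the discs into $s$ packs of $s^{h-1}$ consecutive discs, and play the three-peg solution with the packs. Each move of a pack is carried out by induction, using its source, its target and the $h-1$ spare pegs.

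Taking $s=\lceil K^{1/h}\rceil$ and restricting to $K$ discs gives a solution in time $2^{O(K^{1/h})}$. By Theorem \ref{thm-transfer}(a), a 3-CNF formula in $K$ variables can then be turned into an identity in time at most $2^{\gamma K^{1/h}}$, for a constant $\gamma$. An algorithm for $\Id(S_\Pi)$ running in time $O(2^{\varepsilon\log^h n})$ would therefore solve 3-SAT in time $O(2^{\varepsilon\gamma^hK})$. For small $\varepsilon$ this contradicts ETH.
\end{proof}

\section{Conclusions}

Theorem \ref{thm-transfer} ties the complexity of $\Id(S_\Pi)$ to one combinatorial quantity, the price of $\Pi$. When solutions are easy to construct, a polynomial price gives a $\coNP$-complete problem. An exponential or infinite price gives a problem in $\PP$. Suitable prices in between give Theorems \ref{thm-chain} and \ref{thm-hanoi}. Since the price can be controlled by a Turing machine, no decidable structural condition describes the tractable finite semigroups, unless $\PP=\NP$. This is so even among semigroups with only trivial subgroups.

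Our semigroups are very large, and they are not monoids. Both Proposition \ref{prp-const} and Lemma \ref{lm-upper} use the fact that a variable cannot be replaced by the empty word. We leave open whether the same results hold for finite monoids. The method does not address the solvability of equations or the classification of finite groups. For groups, the price of a conjunction remains a question about modular circuits.

\end{document}
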